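# Existence of the PI-exponent for finite-dimensional algebras, and the Amitsur–Bahturin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the PI-exponent exists for every finite-dimensional algebra over any field. The algebra need not be associative and may carry any additional linear and bilinear operations. In characteristic zero the exponent is an algebraic number, it determines the codimensions up to polynomial factors, and it takes only finitely many values in each dimension. We then prove the Amitsur–Bahturin conjecture, in both its associative and its Lie form, for arbitrary Hopf algebras.

## 1. Introduction

An *algebra* in this paper is a vector space $A$ over a field $F$, together with a set $\Omega$ of linear maps $A\to A$ and bilinear maps $A\times A\to A$. No identities are assumed. A *monomial* of degree $n$ is a composite of operations in which each of $x_1,\dots,x_n$ occurs once. The *codimension* $c_n=c_n(A)$ is the dimension of the span of these monomials in $\operatorname{Hom}(A^{\otimes n},A)$. The *PI-exponent* is
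$$\exp(A)=\lim_{n\to\infty}c_n(A)^{1/n},$$
if the limit exists.

For a single multiplication, $c_n$ is the usual codimension of polynomial identities. If $A$ is a module algebra over a Hopf algebra $H$, adding the operators of $H$ to $\Omega$ gives the $H$-codimensions $c_n^H(A)$, because the action can be moved onto the variables. Graded, differential and $G$-codimensions arise in the same way [7, §§3–4].

### Previous results

The results recalled here are in characteristic zero.

**Existence.** Giambruno and Zaicev [1] proved Amitsur's conjecture that every associative PI-algebra has an integer exponent. The same holds for finite-dimensional Lie algebras (Zaicev [2]) and for finite-dimensional Jordan and alternative algebras (Giambruno, Shestakov and Zaicev [3]).

Finite-dimensional algebras can have non-integer exponents, and in infinite dimension every real number greater than $1$ occurs [4]. In infinite dimension the limit can also fail to exist [5]. Existence is known for finite-dimensional simple algebras (Giambruno and Zaicev [6]) and, more generally, $H$-simple ones (Gordienko [7]). For arbitrary finite-dimensional algebras it has remained open [8, 9], even for solvable Lie superalgebras [10].

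**Hopf actions.** The *Amitsur–Bahturin conjecture* says that $\lim c_n^H(A)^{1/n}$ exists and is an integer for every Hopf algebra $H$ and every finite-dimensional associative [12] or Lie [13] $H$-module algebra $A$.

Gordienko and Kochetov [11] treated actions of reductive groups and semisimple Lie algebras. Gordienko proved the associative conjecture when the Jacobson radical is $H$-stable [14], and when $H$ is obtained from a finite-dimensional semisimple Hopf algebra by iterated Ore extensions by skew-primitive elements [12]. For finite-dimensional semisimple $H$, Karasik [16] proved it for all associative PI-algebras. The Lie conjecture is known for several classes with $H$-stable radicals, including finite-dimensional semisimple $H$ [15], and for Lie algebras simple under a Taft algebra [13].

### New results

Write $u_n\preceq v_n$ if there are constants $C,r$ such that $u_n\le Cn^rv_n$ for all $n\geq1$.

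**Theorem A.** *The PI-exponent exists for every finite-dimensional algebra over any field.*

This includes the ordinary and graded exponents of all finite-dimensional Lie superalgebras. Formula (7) below gives the exponent.

**Theorem B.** *Let $A$ be an algebra of finite dimension $d$ over a field of characteristic zero, and let $\gamma=\exp(A)$.*

1. *If $\gamma\neq0$, then $\gamma^n\preceq c_n(A)\preceq\gamma^n$.*
2. *The number $\gamma$ is algebraic and belongs to a finite set depending only on $d$.*

**Theorem C.** *Let $H$ be any Hopf algebra. Let $A$ be a finite-dimensional associative $H$-module algebra over any field, or a finite-dimensional $H$-module Lie algebra over a field of characteristic zero. Then $\gamma=\lim c_n^H(A)^{1/n}$ exists and is an integer. If $\gamma\ne0$, then $\gamma^n\preceq c_n^H(A)\preceq\gamma^n$. If $A$ is $H$-simple, then $\gamma=\dim A$.*

The antipode need not be bijective. In all three theorems, exponent $0$ means that $c_n=0$ for large $n$.

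The main idea is to compare monomials with products of traces of multiplication operators on composition factors of $A$. The dimensions of the spaces of trace products are supermultiplicative, which gives the limit. Sections 2–4 prove the comparison. Sections 5 and 6, which prove Theorems B and C, analyse the trace products.

## 2. Matrix coefficients and traces

Codimensions do not change under extension of scalars, so we assume that $F$ is algebraically closed. Let $d=\dim A\ge1$. We may also assume that $\Omega$ contains, with each bilinear operation $\mu$, its opposite $\mu^{\rm op}(a,b)=\mu(b,a)$. Put $\mu_a=\mu(a,\cdot)$. We view a monomial as a rooted tree with variables at the leaves and operations at the other vertices.

Let $E\subseteq\operatorname{End}A$ be the unital algebra generated by the unary operations and all $\mu_a$. An *ideal* of $A$ is an $E$-submodule. Let $V_1,\dots,V_s$ be the simple $E$-modules. The representations $\rho_i:E\to\operatorname{End}V_i$ are surjective. By lifting idempotents, choose orthogonal idempotents $e_i\in E$ with
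$$e_1+\dots+e_s=1,\qquad \rho_j(e_i)=\delta_{ij}\operatorname{id}.$$
For $T\subseteq\{1,\dots,s\}$ put
$$N_i=\{a\in A:\rho_i(\mu_{za})=0\text{ for all }z\in E\text{ and all }\mu\},\qquad N_T=\bigcap_{i\in T}N_i,$$
with $N_\varnothing=A$. Thus $N_T$ is the largest ideal whose elements multiply every $V_i$, $i\in T$, to zero.

An *operator monomial* of degree $n\ge0$ is an $E$-valued map $w(x_1,\dots,x_n)=f(x_1,\dots,x_n,\cdot)$, where $f$ is a monomial of degree $n+1$. Equivalently, it is a product of unary operations and operators $\mu_g$, for monomials $g$ in disjoint sets of variables. In particular, $\rho_i(w)$ depends only on the arguments modulo $N_i$. An *operator polynomial* is a linear combination of operator monomials in the same variables. Fix $\kappa$ such that the values of operator monomials of degree at most $\kappa$ span $E$.

### Systems of forms

A *system* $U$ is a sequence of spaces $U(n)$, $n\ge0$, of $n$-linear forms on $A$, each stable under permutations of the variables. The product $UU'$ is spanned by the products of a form in $U$ and a form in $U'$ in complementary sets of variables. This product is commutative and associative.

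Let $\partial_kU$ be spanned by the forms obtained from forms in $U$ by substituting elements of $A$ for at most $k$ variables. Then
$$\partial_k\partial_lU\subseteq\partial_{k+l}U,\qquad(\partial_kU)(\partial_lU')\subseteq\partial_{k+l}(UU').$$

We use the following systems:

- $X$ consists of the constants and the linear forms.
- $\mathcal P$ is spanned by the forms $\varphi\circ f$, where $\varphi\in A^*$ and $f$ is a monomial.
- $K_i$ is spanned by the matrix entries of $\rho_i(w)$, for operator monomials $w$. It contains $1$.
- $C_T$ is spanned by $1$ and all products, in disjoint sets of variables, of forms $\operatorname{tr}\rho_i(w)$ with $i\in T$.

Choosing a basis of $A$ gives
$$d^{-1}c_n\le\dim\mathcal P(n)\le dc_n,\tag{1}$$
$$\dim(\partial_kU)(n)\le\sum_{j=0}^kd^j\dim U(n+j),\qquad
\dim(X^kU)(n)\le\sum_{j=0}^{\min(k,n)}(nd)^j\dim U(n-j).\tag{2}$$
Since $C_T(m)\otimes C_T(n)\subseteq C_T(m+n)$, we also have
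$$\dim C_T(m+n)\ge\dim C_T(m)\cdot\dim C_T(n).\tag{3}$$
Define
$$\gamma_T=\sup_{n\ge1}\,(\dim C_T(n))^{1/n}.$$
The forms in $C_T$ factor through $A/N_T$, so $\gamma_T\le\dim A/N_T$.

The second part of the next lemma uses the trace identity familiar from the work of Razmyslov and Zubrilin; see [22].

**Lemma 1.**

(a) *$K_i\subseteq\partial_\kappa C_{\{i\}}$ and $K_iK_i\subseteq\partial_\kappa K_i$.*

(b) *Let $W=W'/W''$ be a subquotient of the vector space $V_i$, of dimension $k\geq1$. Let $w_1,\dots,w_m$ be operator polynomials in disjoint sets of variables whose values preserve $W'$ and $W''$. Then $\prod_j\operatorname{tr}_W(w_j)\in K_i^k$. In particular, $C_{\{i\}}\subseteq K_i^{\dim V_i}$.*

*Proof.* (a) Since $\rho_i$ is surjective, each entry of $\rho_i(w)$ equals $\operatorname{tr}\rho_i(wz)$ for some $z\in E$. The product of an entry of $\rho_i(w)$ and an entry of $\rho_i(w')$ is an entry of $\rho_i(wzw')$, where $\rho_i(z)$ is a matrix unit. In both cases, express $z$ through values of operator monomials of degree at most $\kappa$.

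(b) For $y\in\operatorname{End}W$ and any $v_1,\dots,v_k\in W$,
$$\operatorname{tr}(y)\det(v_1,\dots,v_k)=\sum_l\det(v_1,\dots,yv_l,\dots,v_k).$$
Start with a basis of determinant $1$ and iterate. This gives
$$\prod_{j=1}^m\operatorname{tr}_W(w_j)=\sum_{J_1\sqcup\dots\sqcup J_k=\{1,\dots,m\}}\det(w_{J_1}v_1,\dots,w_{J_k}v_k),$$
where $w_J$ is the ordered product of the $w_j$ with $j\in J$. Each determinant belongs to $K_i^k$. ∎

## 3. Admissible sets

A *decorated monomial* is a monomial in which elements of $E$, called decorations, are allowed as additional unary operations.

Call $T$ **admissible** if some decorated monomial is nonzero as a map and has every $e_i$, $i\in T$, among its decorations. Singletons are admissible, and so are subsets of admissible sets.

Call $T$ **closed** if $e_jA\subseteq N_T$ for all $j\notin T$. An intersection of closed sets is closed, because $N_T$ grows when $T$ shrinks.

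A *context* is a multilinear function on $E^r$ obtained as follows. Take a decorated monomial, replace $r$ of its decorations by arguments $z_1,\dots,z_r$, substitute elements of $A$ for all its variables, and apply a linear form to the result.

**Lemma 2.** *Let $T=\{i_1,\dots,i_r\}$ be nonempty and admissible, and let $\ell_k\in(\operatorname{End}V_{i_k})^*$. Then the function $\prod_k\ell_k(\rho_{i_k}(z_k))$ is a linear combination of contexts.*

*Proof.* View contexts as linear forms on $E^{\otimes r}$, and put $e=e_{i_1}\otimes\dots\otimes e_{i_r}$. By admissibility there is a context $\ell$ with $\ell(e)\ne0$. For pure tensors $a,b$, the function $z\mapsto\ell(azb)$ is again a context. These functions span the annihilator of the two-sided ideal
$$I=\{z\in E^{\otimes r}:\ell(azb)=0\text{ for all }a,b\}.$$
We have $e\notin I$. A nonzero idempotent does not lie in the radical, so $e$ acts nontrivially on some simple $E^{\otimes r}/I$-module. The only simple $E^{\otimes r}$-module on which $e$ acts nontrivially is $V_{i_1}\otimes\dots\otimes V_{i_r}$. Hence $I$ annihilates this module, and its matrix coefficients vanish on $I$. ∎

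**Proposition 3.** *If $T$ is nonempty and admissible, then $C_T\subseteq\partial_k\mathcal P$ for some $k$.*

*Proof.* By Lemma 1,
$$C_T=\prod_{i\in T}C_{\{i\}}\subseteq\prod_{i\in T}K_i^{\dim V_i}\subseteq\partial_l\Big(\prod_{i\in T}K_i\Big)$$
for some $l$. By Lemma 2, every form in $\prod_{i\in T}K_i$ is a linear combination of forms $\ell(w_1,\dots,w_r)$, where the $w_j$ are operator monomials and $\ell$ belongs to a fixed finite set of contexts. Express the remaining decorations of these contexts through values of operator monomials of degree at most $\kappa$. Then $\ell(w_1,\dots,w_r)\in\partial_{l'}\mathcal P$, with $l'$ independent of the $w_j$. ∎

**Lemma 4.** *Every maximal admissible set is closed.*

*Proof.* Let $T=\{i_1,\dots,i_r\}$ be maximal, and suppose $e_jA\not\subseteq N_T$. After renumbering, $\rho_{i_1}(\mu_{ze_ja})\ne0$ for some $\mu$, $z\in E$ and $a\in A$. Put
$$z_1=e_{i_1}\mu_{ze_ja},\qquad z_k=e_{i_k}\quad(k>1).$$
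All $\rho_{i_k}(z_k)$ are nonzero. By Lemma 2, some context is nonzero at $(z_1,\dots,z_r)$. In that context, replace $z_1$ by the expression $u\mapsto e_{i_1}\mu(ze_jx,u)$, where $x$ is a new variable. The resulting decorated monomial shows that $T\cup\{j\}$ is admissible. Hence $j\in T$. ∎

## 4. The upper bound and the proof of Theorem A

Call a system *$T$-bounded* if it is contained in $X^k\partial_kC_T$ for some $k$. Finite sums and products of $T$-bounded systems are $T$-bounded, since $C_TC_T\subseteq C_T$. The system $X$ is $T$-bounded. By Lemma 1, so are $K_i$ and $\partial_\kappa K_i$ for $i\in T$.

Put $e_T=\sum_{i\in T}e_i$. For a monomial $f$, let $f^T$ be obtained by applying $e_T$ to the output of every vertex, including the leaves and the root.

**Proposition 5.** *If $T$ is closed, the system spanned by the forms $\varphi\circ f^T$, for all $\varphi\in A^*$ and all monomials $f$, is $T$-bounded.*

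*Proof.* Write $e=e_T$. Since $(1-e)A$ lies in the ideal $N_T$, induction on $f$ gives
$$f^T\equiv f\pmod{N_T}.\tag{4}$$
Choose a composition series of ideals $A=I_0\supset\dots\supset I_m=0$. Let $U_q$ be spanned by the forms $\varphi\circ f^T$ with $\varphi(I_q)=0$. We prove by induction that $U_q$ is $T$-bounded, starting with $U_0=0$. Identify $V=I_{q-1}/I_q$ with some $V_i$.

*Case 1: $i\notin T$.* If $\varphi$ vanishes on $I_q$, then $\varphi\circ e$ vanishes on $I_{q-1}$. Since $f^T=ef^T$, we get $U_q=U_{q-1}$.

*Case 2: $i\in T$ and $I_{q-1}\not\subseteq N_i$.* We always have $I_q\subseteq N_i$, so here $I_{q-1}\cap N_i=I_q$. A linear form vanishing on $I_q$ is therefore the sum of one vanishing on $I_{q-1}$ and one, say $\psi$, vanishing on $N_i$.

By the definition of $N_i$, the form $\psi$ is a linear combination of entries of the maps $a\mapsto\rho_i(\mu_{za})$. By (4), $\psi\circ f^T=\psi\circ f\in\partial_\kappa K_i$. Thus $U_q\subseteq U_{q-1}+\partial_\kappa K_i$.

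*Case 3: $i\in T$ and $I_{q-1}\subseteq N_i$.* Work in $A/I_q$. There $\mu(V,V)=0$ for all $\mu$, and $e$ is the identity on $V$. Choose a linear projection $\pi$ onto $V$ and put $\sigma=1-\pi$. For every monomial $g$, the coordinates of $\sigma g^T$ lie in $U_{q-1}$.

For a unary operation $h$ and a bilinear operation $\mu$ we have
$$\pi eh(a)=\rho_i(h)\pi a+\pi eh(\sigma a),$$
$$\pi e\mu(a,b)=\rho_i(\mu_a)\pi b+\rho_i(\mu^{\rm op}_b)\pi a+\pi e\mu(\sigma a,\sigma b).$$
Moreover, $\rho_i(\mu_{g^T})=\rho_i(\mu_g)$ by (4). Apply these formulas recursively, starting at the root of $f$. They express $\pi f^T$ as a sum of terms $\rho_i(w)r$, where $w$ is an undecorated operator monomial and $r$ is a map of one of the forms
$$\pi ex,\qquad\pi eh(\sigma g^T),\qquad\pi e\mu(\sigma g_1^T,\sigma g_2^T)$$
in the remaining variables. Consequently
$$U_q\subseteq U_{q-1}+K_i\,(X+U_{q-1}+U_{q-1}^2).$$

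In each case $U_q$ is $T$-bounded. ∎

**Proposition 6.** *For some $k$, we have $\mathcal P\subseteq\sum_{T\text{ admissible}}X^k\partial_kC_T$.*

*Proof.* Insert $1=\sum e_i$ at the output of every vertex of a monomial $f$. This gives $f=\sum_tf_t$, where $t$ runs over the labellings of the vertices by $1,\dots,s$. The map $f^T$ is the sum of the $f_t$ with $\operatorname{im}t\subseteq T$. If $f_t\ne0$, then $\operatorname{im}t$ is admissible.

Let $T_1,\dots,T_p$ be the maximal admissible sets, and put $T_J=\bigcap_{j\in J}T_j$. Inclusion–exclusion gives
$$f=\sum_{\varnothing\ne J\subseteq\{1,\dots,p\}}(-1)^{|J|+1}f^{T_J}.$$
Every $T_J$ is admissible, and it is closed by Lemma 4. Apply Proposition 5. ∎

**Proof of Theorem A.** Let $\gamma$ be the largest $\gamma_T$ with $T$ admissible. If $\gamma=0$, then Proposition 6, (1) and (2) give $c_n=0$ for large $n$. Otherwise $\gamma\ge1$, and they give
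$$c_n\preceq\gamma^n.\tag{5}$$

Every monomial of degree $n+1\geq2$ is obtained by substituting a monomial of degree $2$ into one of degree $n$. Hence $c_{n+1}\le\binom{n+1}2c_2c_n$. Together with Proposition 3, (1) and (2), this shows that for admissible $T$,
$$\dim C_T(m_n)\preceq c_n\quad\text{whenever }m_n-n\text{ is nonnegative and bounded}.\tag{6}$$

Fix $p\geq1$ and take $m_n=p\lceil n/p\rceil$. By (3) and (6),
$$\liminf c_n^{1/n}\ge(\dim C_T(p))^{1/p}.$$
Take the supremum over $p$ and $T$ and compare with (5). The limit exists, and
$$\boxed{\exp(A)=\max_{T\text{ admissible}}\gamma_T.}\tag{7}$$
∎

## 5. Proof of Theorem B

Let $\operatorname{char}F=0$. The next argument adapts the Razmyslov–Procesi method for bounding the degrees of generators of matrix invariants [22, 23].

**Lemma 7.** *Put $\nu=2^d$ and $n_0=\nu2^\nu$. If $T$ is closed, then $C_T$ is spanned by products of forms in $C_T$ of degree at most $n_0$.*

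*Proof.* For square matrices of a given size $k\le d$ there is a multilinear identity
$$Y_1\cdots Y_\nu=\sum\alpha\,\operatorname{tr}(u_1)\cdots\operatorname{tr}(u_l)\,u_0.\tag{8}$$
In each term $\alpha\in\mathbb Q$, $l\ge1$, and the $u_j$ are words in the $Y$'s, of which only $u_0$ may be empty.

To see this, take the algebra generated by generic matrices and the traces of their products, and factor out the ideal generated by the traces of nonempty words. By Cayley–Hamilton, the positive part of the quotient satisfies $y^k=0$. By the Dubnov–Ivanov–Nagata–Higman theorem, products of $2^k$ of its elements vanish. Taking multilinear components gives (8).

Now let $i\in T$ and let $w$ be an operator monomial of degree greater than $n_0$. By induction on degree, it suffices to write $\operatorname{tr}\rho_i(w)$ as a sum of products of two forms of positive degree in $C_T$. Factor $w=y_1\cdots y_p$, where each $y_j$ has the form $h\mu_fh'$, with $f$ a monomial and $h,h'$ products of unary operations.

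If $p>\nu$, apply (8) to $\rho_i(y_1),\dots,\rho_i(y_\nu)$, multiply by the remaining factors, and take the trace.

If $p\le\nu$, one of the monomials $f$ has degree greater than $2^\nu$. Its tree has a path from the root to a leaf through at least $\nu$ binary vertices. Thus $f=w_1\cdots w_\nu x$, with operator monomials $w_j$ of positive degree. Apply (8) to their action on $A/N_T$.

Since $T$ is closed, all composition factors of $A/N_T$ are among the $V_j$ with $j\in T$. Traces on $A/N_T$ therefore belong to $C_T$. We obtain
$$f\equiv\sum t\,f'\pmod{N_T},$$
where each $t\in C_T$ has positive degree and each $f'$ is a monomial containing $x$. Substituting this into $\operatorname{tr}\rho_i(w)$ finishes the proof. ∎

For a probability vector $p$, put $\Phi(p)=\prod_ip_i^{-p_i}$, with $0^0=1$. For a partition $\lambda$ of $n$, let $\chi_\lambda$ be the corresponding irreducible character of $S_n$. If $\lambda$ has at most $k$ parts, the hook formula and the usual estimates for multinomial coefficients give
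$$(n+k)^{-k^2-k}\,\Phi(\lambda/n)^n\le\chi_\lambda(1)\le\Phi(\lambda/n)^n.\tag{9}$$

Assume $\gamma\ne0$, and choose a maximal admissible $T$ with $\gamma_T=\gamma$. It is closed by Lemma 4. Let $\Lambda$ be the set of partitions $\lambda$ such that $\chi_\lambda$ occurs in $C_T(|\lambda|)$. By Schur–Weyl duality for $(A^*)^{\otimes n}$, these partitions have at most $d$ parts, and the total multiplicity in degree $n$ is polynomially bounded.

**Step 1: $\Lambda$ is a finitely generated monoid, with finitely many possibilities for each $d$.** Let $Y=F^d$ and consider the coinvariants
$$R=\bigoplus_n\big(C_T(n)\otimes Y^{\otimes n}\big)_{S_n}\subseteq\operatorname{Sym}(A^*\otimes Y).$$
This is a $GL(Y)$-stable subalgebra of a polynomial ring, so it is a domain. By Schur–Weyl duality, its set of highest weights is $\Lambda$. By Lemma 7, it is an equivariant quotient of
$$\widetilde R=\operatorname{Sym}\Big(\bigoplus_{n=1}^{n_0}(Y^{\otimes n})^{\oplus d^n}\Big).$$

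The Hadžiev–Grosshans theorem [21, §9] says that if a reductive group acts rationally on a finitely generated commutative algebra, then the invariants of a maximal unipotent subgroup are finitely generated. Choose highest weight vectors $g_1,\dots,g_l$ of positive degree generating these invariants in $\widetilde R$. They can be chosen over $\overline{\mathbb Q}$, so their weights depend only on $d$.

By complete reducibility, their images generate the corresponding invariants in $R$. Since $R$ is a domain, $\Lambda$ is exactly the monoid generated by the weights of those $g_j$ whose images are nonzero. This proves Step 1.

Call these weights $\lambda^1,\dots,\lambda^r$, and let $\Delta$ be the convex hull of the points $\lambda^j/|\lambda^j|$. It is a rational polytope, the moment polytope of $R$. Let $p$ maximize $\Phi$ on $\Delta$.

**Step 2: $\gamma=\Phi(p)$ and $\gamma^n\preceq c_n$.** By (9), $\dim C_T(n)\preceq\Phi(p)^n$. With (3), this gives $\gamma\le\Phi(p)$.

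Conversely, write $p=\sum t_j\lambda^j$ with $t_j\ge0$, and put
$$\lambda(n)=\sum_j\lceil nt_j\rceil\lambda^j\in\Lambda,\qquad m_n=|\lambda(n)|.$$
Then $m_n-n$ is nonnegative and bounded, and $\lambda(n)/m_n=p+O(1/n)$. Therefore
$$m_n\log\Phi(\lambda(n)/m_n)=n\log\Phi(p)+O(\log n).$$
By (9) and (6), $\Phi(p)^n\preceq c_n$. With (5), this proves Step 2 and part 1 of the theorem. By Step 1, there are only finitely many possible values of $\gamma$ for each $d$.

**Step 3: $\Phi(p)$ is algebraic.** Let $L$ be the affine hull of the face of $\Delta$ containing $p$ in its relative interior. It is defined over $\mathbb Q$. Any coordinate that vanishes at $p$ vanishes on $L$, and we discard those coordinates.

On the positive part of $L$, the function $\log\Phi$ is strictly concave, and $p$ is its unique critical point. Directions $v$ in $L$ satisfy $\sum v_i=0$. So $p$ is the unique positive point of $L$ such that
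$$\prod_ip_i^{v_i}=1$$
for all $v$ in a basis of integer direction vectors. Thus $\{p\}$ is a semialgebraic set defined over $\mathbb Q$. By Tarski–Seidenberg, the $p_i$ are algebraic.

Choose a rational point $q\in L$. Criticality gives $\sum(p_i-q_i)\log p_i=0$. Hence $\gamma=\prod_ip_i^{-q_i}$ is algebraic. ∎

## 6. The Amitsur–Bahturin conjecture

We write $S$ for the antipode and $h_1\otimes h_2$ for the coproduct of $h$, omitting summation signs. In this section "ideal" has its ordinary meaning, so the $E$-submodules of $A$ are the $H$-stable ideals. We shall prove that $\gamma_T=\dim A/N_T$.

### 6.1. Spaces of bilinear forms

Let $\mathcal B$ be a space of bilinear forms on a vector space $B$ of finite dimension $\delta\geq1$. A pair of subspaces $(P,Q)$ is *null* if $\beta(P,Q)=0$ for all $\beta\in\mathcal B$. Its *size* is $\dim P+\dim Q$.

We use the following standard theorem on noncommutative rank, valid over an algebraically closed field of any characteristic; see [20].

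> If every null pair has size at most $\delta$, then for some $k$ there are $\beta_j\in\mathcal B$ and bilinear forms $\tau_j$ on $F^k$ such that $\sum_j\beta_j\otimes\tau_j$ is nondegenerate on $B\otimes F^k$.

In the terminology of [20], a matrix space with no shrunk subspace has a nonsingular blow-up.

**Lemma 8.** *Suppose every null pair has size at most $\delta$. Let $\langle\mathcal B\rangle$ be the system on $B$ spanned by products of forms in $\mathcal B$. Then $\delta^n\preceq\dim\langle\mathcal B\rangle(n)$ as $n$ runs over the multiples of some positive integer.*

*Proof.* Take a nondegenerate form $\widetilde\beta=\sum\beta_j\otimes\tau_j$ as above, and put $q=k\delta$. Then
$$\langle\widetilde\beta\rangle(n)\subseteq\langle\mathcal B\rangle(n)\otimes((F^k)^*)^{\otimes n}.$$
The form $\det(\widetilde\beta(x_i,y_j))_{i,j\le q}$ is a nonzero multiple of $\det(x_1,\dots,x_q)\det(y_1,\dots,y_q)$. So for $n=2qt$, the space $\langle\widetilde\beta\rangle(n)$ contains every product of $2t$ determinants in disjoint sets of variables.

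For each standard tableau with $q$ rows and $2t$ columns, take the product of the determinants given by its columns. The lexicographically first tuple of basis vectors on which this product is nonzero assigns the $j$th basis vector to the variables in row $j$. These tuples are distinct, so the products are linearly independent in any characteristic. By (9), $q^n\preceq\dim\langle\widetilde\beta\rangle(n)$. Divide by $k^n$. ∎

Call a null pair of maximal size *extremal*. If $(P,Q)$ and $(P',Q')$ are extremal, then $(P\cap P',Q+Q')$ and $(P+P',Q\cap Q')$ are null and have the same total size. Both are therefore extremal. Hence there is an extremal pair $(P,Q)$ whose second member contains the second member of every extremal pair. We call it the *canonical pair*. By maximality, $P$ is the left orthogonal of $Q$.

**Lemma 9.** *Let $B$ be a module over a Hopf algebra $H$. Suppose that for all $\beta\in\mathcal B$ and $h\in H$, the form $\beta^h(a,b)=\beta(h_1a,h_2b)$ lies in $\mathcal B$. Then both members of the canonical pair are stable under $S^2(H)$.*

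*Proof.* Write $h\circ a=S^2(h)a$. Let $0\neq g\in H$. Choose a finite-dimensional subcoalgebra $D$ containing $g$, and a basis $g^1,\dots,g^k$ of $D$ with $g^k=g$. Define endomorphisms of $B\otimes D$ and $\operatorname{Hom}(D,B)$ by
$$\Psi(a\otimes h)=(h_1\circ a)\otimes h_2,\qquad(\Theta f)(h)=h_1\circ f(h_2).$$
Both are injective. A left inverse of $\Psi$ is $a\otimes h\mapsto S(h_1)a\otimes h_2$, because $S(h_2)S^2(h_1)=\varepsilon(h)1$. A left inverse of $\Theta$ sends $f$ to $h\mapsto S(h_1)\circ f(h_2)$.

For $\beta\in\mathcal B$, pair the two spaces by $(a\otimes h,f)\mapsto\beta(a,f(h))$. The subspaces
$$P'=\Psi(P\otimes D),\qquad Q'=\Theta(\operatorname{Hom}(D,Q))$$
are orthogonal for every $\beta$. Indeed, for $a\in P$ and $f\in\operatorname{Hom}(D,Q)$,
$$\beta(h_1\circ a,h_2\circ f(h_3))=\beta^{S^2(h_1)}(a,f(h_2))=0.$$

Use the basis of $D$ to identify both spaces with $B^k$. The pairing becomes $\sum_j\beta(a_j,b_j)$. Put
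$$P_j=\{a_j:a\in P',\ a_1=\dots=a_{j-1}=0\},$$
$$Q_j=\{b_j:b\in Q',\ b_{j+1}=\dots=b_k=0\}.$$
Each $(P_j,Q_j)$ is null. Their sizes add up to $\dim P'+\dim Q'=k(\dim P+\dim Q)$, so each is extremal. In particular, $Q_k\subseteq Q$.

For $b\in Q$, take $f=\varepsilon(\cdot)b$. Then $g\circ b=(\Theta f)(g)\in Q_k\subseteq Q$. Thus $Q$ is stable. Finally, for $a\in P$ and $b\in Q$,
$$\beta(h\circ a,b)=\beta^{S^2(h_1)}(a,S(h_2)\circ b)=0,$$
so $P$ is stable too. ∎

### 6.2. Algebras with no nilpotent stable ideals

We use the following theorem of Skryabin and Van Oystaeyen ([18, Theorem 1.1] and [19, Lemma 4.2]; see [12, §2.3] for this formulation).

> For any Hopf algebra $H$, a finite-dimensional unital associative $H$-module algebra with no nonzero nilpotent $H$-stable ideal is a direct product of $H$-simple algebras.

**Lemma 10.** *Such an algebra $R$ is Frobenius, and every $S^2(H)$-stable ideal of $R$ is $H$-stable.*

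The Frobenius property and the freeness argument below are due to Skryabin [17]. We include the proof to make clear that the antipode need not be bijective.

*Proof.* By the decomposition theorem, we may assume that $R$ is $H$-simple.

Let $M$ be a finite-dimensional right $R$-module with an $H$-action satisfying $h(mr)=(h_1m)(h_2r)$. We claim that some direct power of $M$ is free.

Choose a maximal ideal $\mathfrak m$ maximizing $\dim(M/M\mathfrak m)/\dim(R/\mathfrak m)$. After replacing $M$ by a power, this ratio is an integer $n$. By Nakayama's lemma, $M$ has $n$ generators $m_1,\dots,m_n$.

Let $D\subseteq H$ be a finite-dimensional subcoalgebra. Under convolution, $\operatorname{Hom}(D,M)$ is a right $\operatorname{Hom}(D,R)$-module. Write $\widehat m(h)=hm$, so that $\widehat{mr}=\widehat m*\widehat r$. The map $f\mapsto(h\mapsto h_1f(h_2))$ is bijective on $\operatorname{Hom}(D,M)$, as in Lemma 9. It sends $\varphi(\cdot)m$ to $\widehat m*\varphi$ for $\varphi\in D^*$. Hence the $\widehat m_i$ generate $\operatorname{Hom}(D,M)$.

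By dimension, their images form a basis of $\operatorname{Hom}(D,M/M\mathfrak m)$ over $\operatorname{Hom}(D,R/\mathfrak m)$. If $\sum m_ir_i=0$, then $\sum\widehat m_i*\widehat r_i=0$, so $Dr_i\subseteq\mathfrak m$. As $D$ is arbitrary, each $r_i$ lies in $\{r:Hr\subseteq\mathfrak m\}$. This is a proper $H$-stable ideal, hence zero. The claim follows.

Now take $M=R^*$, with $(\lambda r)(x)=\lambda(rx)$ and $(h\lambda)(x)=\lambda(S(h)x)$. The compatibility condition holds because
$$S(h_1)\big((h_2r)x\big)=r\,(S(h)x).$$
By the claim and Krull–Schmidt, $R^*\cong R$. So $R$ is Frobenius.

If $I$ is an $S(H)$-stable ideal, then $I^\perp\subseteq R^*$ is an $H$-stable submodule annihilated by $I$. By the claim it is zero or faithful. So $I=R$ or $I=0$. Thus $R$ is simple under the Hopf subalgebra $S(H)$. Repeating the argument for $S(H)$ shows that $R$ is $S^2(H)$-simple. ∎

### 6.3. Proof of Theorem C

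Fix an admissible $T$, and put
$$B=A/N_T,\qquad\delta=\dim B,\qquad V=\bigoplus_{i\in T}V_i.$$
If $\delta=0$, then $\gamma_T=0$. Assume $\delta>0$.

Each $V_i$ is a quotient of $H$-stable ideals of $A$. It is therefore a $B$-bimodule in the associative case, and a Lie $B$-module in the Lie case, with a compatible $H$-action.

Choose a composition series of each $V_i$ as an ordinary left $B$-module, forgetting $H$. Let $\mathcal W$ be the finite list of factors. In the associative case, also choose composition series of the $V_i$ as right modules, and add the duals of their factors to $\mathcal W$. Write $\theta_W:B\to\operatorname{End}W$ for the representation on $W\in\mathcal W$.

**Step 1. If $I$ is an $S^2(H)$-stable ideal of $B$ and $\theta_W(I)=0$ for all $W\in\mathcal W$, then $I=0$.**

*Associative case.* Suppose an $H$-stable ideal $J$ of $B$ acts nilpotently on $V$ from both sides. Then $JV_i$ and $V_iJ$ are proper $E$-submodules of $V_i$, hence zero. By the definition of $N_T$, $J=0$.

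In particular, $B$ has no nonzero nilpotent $H$-stable ideal, and neither does its unitalization. By the decomposition theorem, $B$ is a product of some of the $H$-simple factors of that unitalization. So $B$ is a unital $H$-module algebra. By Lemma 10, $B$ is Frobenius and $I$ is $H$-stable. The preceding paragraph now gives $I=0$.

*Lie case.* Let $\theta:B\to\operatorname{End}V$ be the representation. The action $h\cdot u=h_1uS(h_2)$ makes $\operatorname{End}V$ an $H$-module algebra, and $h\cdot\theta(a)=\theta(ha)$. So $\ker\theta$ is an $H$-stable ideal, and it is zero by the definition of $N_T$.

The unital algebra $R$ generated by $\theta(B)$ is $H$-stable. If $J$ is a nilpotent $H$-stable ideal of $R$, then each $JV_i$ is a proper $E$-submodule, so $J=0$. The ideal $R\theta(I)R$ is $S^2(H)$-stable. It is nilpotent because it kills every composition factor of $V$. By Lemma 10 it is $H$-stable, hence zero. Thus $I=0$.

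**Step 2. Let $\mathcal B$ be spanned by the forms**
$$\beta_{W,h}(a,b)=\operatorname{tr}\big(\theta_W(h_1a)\,\theta_W(h_2b)\big),\qquad W\in\mathcal W,\ h\in H.$$
**Then every null pair has size at most $\delta$.**

We have $(\beta_{W,g})^h=\beta_{W,gh}$. By Lemma 9, the canonical pair $(P,Q)$ is $S^2(H)$-stable. It suffices to bound its size.

*Associative case.* Here $\beta_{W,h}(a,b)=\operatorname{tr}\theta_W(h(ab))$. For every unit $u\in B$, the pair $(Pu^{-1},uQ)$ is extremal, so $uQ\subseteq Q$. Units span $B$, so $Q$ is a left ideal. Its left orthogonal $P$ is then a right ideal. Thus $QP$ is an $S^2(H)$-stable two-sided ideal.

For $p\in P$, $q\in Q$ and $a\in B$,
$$\operatorname{tr}\theta_W(qpa)=\beta_{W,1}(p,aq)=0.$$
By Burnside's theorem, $\theta_W(B)$ is $0$ or $\operatorname{End}W$. So $\theta_W(QP)=0$, and Step 1 gives $QP=0$. Hence $Q$ and $P$ are orthogonal under a nondegenerate Frobenius form on $B$. It follows that $\dim P+\dim Q\le\delta$.

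*Lie case.* Every $\beta=\beta_{W,h}$ is invariant. Suppressing $\theta_W$, we have
$$\beta([a,x],b)=\operatorname{tr}\big([h_1a,h_2x]\,h_3b\big)=\operatorname{tr}\big(h_1a\,[h_2x,h_3b]\big)=\beta(a,[x,b]).$$
So Lemma 9 also applies to the adjoint action of the universal enveloping algebra of $B$, whose antipode has square the identity. Hence $P$ and $Q$ are ideals.

Put $I=P\cap Q$. Then $\operatorname{tr}(\theta_W(a)\theta_W(b))=0$ for $a,b\in I$. By Cartan's criterion, $\theta_W(I)$ is solvable. A solvable ideal of an irreducible linear Lie algebra consists of scalars [24, §19.1], and the trace condition forces these scalars to vanish. Step 1 gives $P\cap Q=0$, so $\dim P+\dim Q\le\delta$.

**Step 3. Conclusion.** Regard the forms in $\mathcal B$ as forms on $A$. Each $\beta_{W,h}$ is the trace, on a subquotient of some $V_i$, of an operator polynomial whose values preserve the chosen series. For left factors this polynomial is $v\mapsto(h_1x)((h_2y)v)$. For right factors it is $v\mapsto(v(h_1x))(h_2y)$.

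In a product of these forms, group the factors by $W$. Since $\mathcal W$ is finite, Lemma 1(b) and then Lemma 1(a) give
$$\langle\mathcal B\rangle\subseteq\partial_kC_T$$
for some $k$. By Step 2, Lemma 8 and (2), there are integers $m_n$, with $m_n-n$ nonnegative and bounded, such that $\delta^n\preceq\dim C_T(m_n)$.

Since $\gamma_T\le\delta$, we get $\gamma_T=\delta$. By (6), also $\delta^n\preceq c_n^H(A)$. Formula (7) now becomes
$$\boxed{\lim_{n\to\infty}c_n^H(A)^{1/n}=\max_{T\text{ admissible}}\dim A/N_T.}$$
This is an integer, and (5) gives the matching upper bound for $c_n^H(A)$.

If $A$ is $H$-simple, then $A$ is a simple $E$-module and $A^2\neq0$. So $s=1$ and $N_1=0$, and the exponent is $\dim A$. ∎
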